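\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Hp}{{\dot H^1}}
\newcommand{\Hm}{{\dot H^{-1}}}

\begin{document}

\title{Nonlinear Landau damping to relativistic star clusters\\ with prescribed final states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the spherically symmetric Einstein-Vlasov system, we construct non-static, future geodesically complete solutions which relax to a static star cluster by phase mixing. The cluster may be any isotropic King model, or polytrope with exponent at least one, of finite radius. Its redshift is arbitrary and it may be linearly unstable. The final state is a prescribed Gevrey perturbation, not necessarily small, carried by orbits with non-degenerate radial frequency. The metric converges like $e^{-t^\gamma}$ with $\gamma<1$ close to $1$, and in general it does not converge exponentially. The main idea is to solve from $t=\infty$ with a weight which dominates the polynomial growth of the linearized flow, and to show by velocity averaging that the echoes are small in this weight.
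\end{abstract}

\section{Introduction}

The Einstein-Vlasov (EV) system models a collisionless gas of unit-mass particles, such as a star cluster, in general relativity. It reads
\begin{equation}\label{EV}
\mathbf G=8\pi\mathbf T,\qquad f\ \text{is constant along the geodesic flow of }\mathbf g,
\end{equation}
where $\mathbf g$ is the spacetime metric, $\mathbf G$ is its Einstein tensor, $f\ge0$ is the particle distribution on the mass shell, and $\mathbf T$ is the energy-momentum tensor of $f$. We consider spherically symmetric, asymptotically flat solutions with a regular center. The standard static ones are the polytropes and the King models~\cite{RaR}.

Since the work of Lynden-Bell~\cite{LB}, stellar systems have been expected to reach equilibrium by a gravitational form of Landau damping: $f$ develops finer and finer oscillations, while its velocity averages and the field converge. For homogeneous plasmas this mechanism is well understood. Caglioti and Maffei~\cite{CM} found the first nonlinearly damped solutions by prescribing the state at $t=\infty$, and their result was extended in~\cite{HV,BCGIR,IPWW}. Mouhot and Villani~\cite{MV} proved damping for all small analytic perturbations of a stable equilibrium. Much less is known for trapped particles. In Newtonian gravity there are linear damping theorems~\cite{HRSS,HS}, and Chaturvedi and Luk~\cite{CL} proved nonlinear phase mixing in a Kepler potential over a long finite time.

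For (\ref{EV}), small solutions disperse~\cite{RR,LT,FJS}. The spectral stability of static clusters is studied in~\cite{IT,HLR,LW}, where highly relativistic ones are shown to have growing modes. Damped oscillations about static clusters have been studied numerically~\cite{AR,GKL}. Phase mixing on a fixed black hole background was treated in~\cite{RS}. The closest earlier work is that of Eo~\cite{Eo}, who proved nonlinear phase mixing for a small amount of matter on bound orbits near Schwarzschild, up to the finite time at which echoes are expected to matter. To our knowledge it has remained open whether any solution of (\ref{EV}) with a time-dependent metric relaxes to a static cluster by phase mixing.

We answer this question affirmatively. Let $f_0$ be a King model or a polytrope, and let $\Phi_t$ be its geodesic flow. For an infinite-dimensional class of perturbations $g$, we construct a solution which exists for all future time and satisfies $f(t)-f_0-g\circ\Phi_{-t}\to0$. We assume neither that $g$ is small nor that $f_0$ is weakly relativistic or stable. This is a theorem on the final state problem. We do not claim that all nearby solutions relax, which cannot be expected for an unstable cluster.

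The contraction argument of~\cite{CM} needs the field to decay exponentially, at a rate which beats the self-interaction. No such decay is available here, because the radial frequencies of the perturbation stay away from zero (Corollary~\ref{cor}(iii)). We use the weight $e^{-t^\gamma}$ instead, and must then account for three effects: the response of the cluster, which may contain oscillating and growing modes; the echoes produced by $g$, which are linear in the unknown and have a coefficient growing like $t$; and the exponential separation of geodesics near unstable circular orbits.

We take several ingredients from earlier work. The characteristics from infinity are those of~\cite{CM}. A late starting time replaces smallness as in~\cite{BCR}, and higher derivatives are allowed to lose powers of $t$ in the weight as in~\cite{SJ}. The gauge is that of Rendall~\cite{Ren}, and its gain of two derivatives was exploited for phase mixing in~\cite{Eo}. Our non-degeneracy condition is a version of those in~\cite{CL,Eo}. The linear theory rests on a theorem of Lin and Zeng~\cite{LZ}, which was applied to the linearized EV system, in another gauge, in~\cite{HLR}.

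Section 2 fixes the notations and states the results. Section 3 collects lemmas on the field equations and the linearized flow. Section 4 studies phase mixing on the static background. The main theorem is proved in Section 5, and the further properties of the solutions in Section 6. Section 7 concludes.

\section{Notations and the main result}

\subsection{Notations}

Write $z=(x,p)\in\mathbb R^3\times\mathbb R^3$, where $p$ is the covariant momentum. Set $L=|x\times p|$, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $\{a,b\}=\nabla_xa\cdot\nabla_pb-\nabla_pa\cdot\nabla_xb$. All unknowns and function spaces are spherically symmetric, i.e., invariant under $O(3)$. We use maximal-isotropic coordinates:
\begin{equation}
\mathbf g=-\alpha^2\rd t^2+\psi^4|\mathrm dx+\beta\rd t|^2,\qquad \chi=\alpha\psi,\qquad U=(\psi,\chi,\beta),
\end{equation}
with $U\to(1,1,0)$ as $|x|\to\infty$. The geodesics, parametrized by $t$, are the trajectories of the Hamiltonian $H_U(t,z)=\cH(U(t,x),p)$, where
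\begin{equation}
\cH(U,p)=\frac\chi\psi\,\mathsf e-\beta\cdot p,\qquad \mathsf e=\sqrt{1+\psi^{-4}|p|^2}.
\end{equation}
The energy density, the current and the trace of the stress are
\[
\rho=\psi^{-6}\!\int\mathsf ef\rd p,\qquad J=\psi^{-6}\!\int pf\rd p,\qquad \Sigma=\psi^{-10}\!\int\frac{|p|^2}{\mathsf e}f\rd p .
\]
Put $(\sS\beta)_{ij}=\partial_i\beta_j+\partial_j\beta_i-\frac23\delta_{ij}\dv\beta$, $A=\psi^4\sS\beta/(2\alpha)$ and $|A|^2=|\sS\beta|^2/(4\alpha^2)$. The reduced field equations are
\begin{equation}\label{field}
\begin{gathered}
\Delta\psi=-\psi^5\big(2\pi\rho+\tfrac18|A|^2\big),\qquad
\Delta\chi=\chi\psi^4\big(2\pi(\rho+2\Sigma)+\tfrac78|A|^2\big),\\
\dv(\psi^2A)=8\pi\psi^6J .
\end{gathered}
\end{equation}
For a metric perturbation $u=(u_\psi,u_\chi,\beta)$ and a source $S$ we use the norms
\begin{gather*}
\|u\|_\Hp=\|\nabla u\|_{L^2(\mathbb R^3)},\qquad \|S\|_Y=\|\langle x\rangle^5S\|_{L^\infty},\\
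\|u\|_X=\sum_{j=0}^2\Big(\|\langle x\rangle^{1+j}\nabla^j(u_\psi,u_\chi)\|_{L^\infty}+\|\langle x\rangle^{2+j}\nabla^j\beta\|_{L^\infty}\Big).
\end{gather*}
The embedding $X\subset\Hp$ is compact, $Y\subset L^{6/5}\subset\Hm$, and by interpolation
\begin{equation}\label{interp}
\|u\|_{C^1}\le C\|u\|_\Hp^{2/5}\|u\|_X^{3/5}.
\end{equation}

By a \emph{solution} we mean a pair $(U,f)$ with the following properties. The functions $U,\nabla_xU,\nabla_x^2U$ are continuous, and $\partial_tU\in L^\infty_{loc}(\Hp)$. The function $f\ge0$ is continuous, compactly supported in $z$, and constant along the trajectories of $H_U$. The slices $t=\text{const}$ are maximal, and all the Einstein equations hold in $L^2_{loc}$. Proposition~\ref{prop_reg} gives classical solutions for moderate fields.

\subsection{Static clusters and their orbits}

Fix a static solution $U_0=(\psi_0,\chi_0,0)$, $f_0=\varphi(H_0)\not\equiv0$, where $H_0=H_{U_0}$. We assume:
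\begin{itemize}
\item ({\bf A1}) $\varphi(E)=(E_0-E)_+^\nu\,\phi(E)$ is non-increasing, with $0<E_0<1$, $\nu\ge1$, and $\phi$ positive and analytic on $(0,\infty)$.
\end{itemize}
This includes the polytropes $(1-E/E_0)^\nu_+$ and the King model $(e^{1-E/E_0}-1)_+$. The condition $E_0<1$ says that the radius is finite. For $\nu<3/2$ such a cluster exists for every central value of $E_0/\alpha_0>1$, see~\cite{RaR}. The density and the pressure are non-increasing $C^1$ functions of the lapse $\alpha_0$, analytic for $\alpha_0<E_0$, and $\alpha_0$ increases with $|x|$. Hence $U_0$ is $C^3$, analytic inside the cluster, and equal to the Schwarzschild metric outside.

Let $\Phi_t$ be the flow of $H_0$, and write $\cD a=\{a,H_0\}$. Put $E_1=(1+E_0)/2$. The sets $\Omega_0=\{H_0\le E_0\}$ and $\Omega=\{H_0\le E_1\}$ are compact and invariant. Let $B$ be a ball containing the $x$-projection of $\Omega$.

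Let $\cO\subset\{H_0<E_0\}$ be the union of the orbits with $L>0$ on which $|x|$ oscillates between two turning points where $\cD(x\cdot p)\ne0$. This set is open. The radial period $2\pi/\omega$ is analytic on it, and $\Phi_{2\pi/\omega(z)}z$ is a rotated copy of $z$. We call an orbit in $\cO$ \emph{admissible} if $\nabla_p\omega\neq0$ at each of its points. The union $\cA$ of the admissible orbits is open and invariant.

Some secondary statements use the following condition, in which $r$ is the area radius and $m(r)$ is the mass function of the cluster:
\begin{itemize}
\item ({\bf W}) $2m(r)/r<1/5$ for all $r>0$.
\end{itemize}

\begin{proposition}\label{prop_adm}
Under ({\bf A1}) the set $\cA$ is non-empty. Under ({\bf A1}) and ({\bf W}) it has full measure in $\Omega_0$. Condition ({\bf W}) holds if the central redshift $1/\alpha_0(0)-1$ is at most $1/10$.
\end{proposition}

\subsection{Our main result}

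The final state is $f_0+g$, where $g$ is spherically symmetric and satisfies:
\begin{itemize}
\item ({\bf A2}) $g$ has compact support in $\cA$, and $|\partial^ag|\le C^{|a|+1}(|a|!)^\sigma$ for all multi-indices $a$;
\item ({\bf A3}) $f_0+g\ge0$, and $\int_0^{2\pi/\omega(z)}g(\Phi_tz)\rd t=0$ for all $z\in\cA$.
\end{itemize}
We write $g(t)=g\circ\Phi_{-t}$ and $F(t)=f_0+g(t)$.

\begin{theorem}\label{thm}
Assume ({\bf A1}). There is $\sigma_0>1$, depending only on the static solution, with the following property. Let $1<\sigma<\sigma_0$ and $0<\gamma<1/\sigma$, and let $g$ satisfy ({\bf A2}) and ({\bf A3}). Then there are $T\ge0$ and a solution $(U,f)$ of the EV system on $[T,\infty)$, with $f(t)$ supported in $\Omega$, such that
\begin{equation}\label{main}
\|U(t)-U_0\|_X+\|f(t)-f_0-g\circ\Phi_{-t}\|_{L^\infty}\le Ce^{-t^\gamma},\qquad t\ge T.
\end{equation}
If $g$ is replaced by a sufficiently small positive multiple of itself, one can take $T=0$.
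\end{theorem}

\begin{corollary}\label{cor}
These solutions have the following properties.
\begin{enumerate}
\item[(i)] The spacetime is future causally geodesically complete.
\item[(ii)] $\rho,J,\Sigma$ converge uniformly to their static values at the rate $e^{-t^\gamma}$. Moreover $f(t)\rightharpoonup f_0$ weakly, while $\|f(t)-f_0\|_{L^q}\to\|g\|_{L^q}$ for $1\le q\le\infty$.
\item[(iii)] If $\int pg\rd p\not\equiv0$, then $e^{ct}\|U(t)-U_0\|_{L^\infty}$ is unbounded for every $c>0$. In particular the metric is time-dependent at arbitrarily late times.
\end{enumerate}
\end{corollary}

\begin{proposition}\label{prop_reg}
If ({\bf W}) also holds, then $f$ is locally Lipschitz. If in addition $\nu>1$, then $f$ is $C^1$, the derivatives of $\mathbf g$ which occur in $\mathbf G$ are continuous, and the solution is classical.
\end{proposition}

Every cluster has final states as in (iii). Take a Gevrey bump $q\ge0$ concentrated near the pericenters of an admissible orbit, and let $g$ be a small multiple of $\cD q$. Then ({\bf A2}) and ({\bf A3}) hold, and $\int(x\cdot p)\cD q\rd z=-\int q\,\cD(x\cdot p)\rd z\ne0$.

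The proof is a fixed-point argument for $u=U-U_0$. Three points deserve mention.
\begin{enumerate}
\item The weight $e^{-t^\gamma}$ restricts the interaction at time $t$ to a window of length about $t^{1-\gamma}$. The growth of the linearized flow therefore costs only a small power of $t$, once the decaying modes are integrated forward in time.
\item The echo term gains a fixed power $t^{-1/4}$, whatever the size of $g$ (Lemma~\ref{lem_echo}). This pays for the preceding loss when $\gamma$ is close to $1$.
\item Geodesics may separate exponentially, but we compare them only over a time of order $t^\gamma$. This is much longer than the window, and short enough for the weight to absorb the separation (Lemma~\ref{lem_rem}).
\end{enumerate}

\section{Preliminaries}

\subsection{The reduced system implies the Einstein equations}

\begin{lemma}\label{lem_red}
Let $U-U_0$ be bounded in $X$ and Lipschitz in $t$ with values in $\Hp$, with $\psi,\chi$ bounded below by a positive constant. Let $f$ be continuous, supported in $\Omega$ and constant along the trajectories of $H_U$. If (\ref{field}) holds for each $t$, then the slices are maximal and $\mathbf G=8\pi\mathbf T$ in $L^2_{loc}$.
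\end{lemma}
\begin{proof}
Let $\bar{\mathbf g}=\psi^4\delta$, with connection $D$ and scalar curvature $\bar R$, and let $n=\alpha^{-1}(\partial_t-\beta\cdot\nabla)$. The second fundamental form is $K=A+\frac13k\bar{\mathbf g}$, where $k=\alpha^{-1}\dv\beta-6\psi^{-1}n(\psi)$. Decompose a symmetric tensor $\mathbf E$ into $e=\mathbf E(n,n)$, $\mathsf m_i=-\mathbf E(n,\partial_i)$ and $s_{ij}=\mathbf E_{ij}$. We use the standard $3+1$ formulas~\cite{Gou}. The normal and tangential parts of the divergence of $\mathbf E$ are, up to non-zero factors,
\begin{equation}\label{div}
\begin{split}
&n(e)-ke+\alpha^{-2}D^i(\alpha^2\mathsf m_i)-K^{ij}s_{ij},\\
&\mathcal L_{\alpha n}\mathsf m_i-\alpha k\mathsf m_i+D^j(\alpha s_{ij})+eD_i\alpha .
\end{split}
\end{equation}

First let $U$ be any smooth field, not necessarily a solution. Define $\mathbf Z$ by
\[
e=\tfrac13k^2,\qquad \mathsf m=-\tfrac23Dk,\qquad s=\tfrac13\big(2n(k)-k^2\big)\bar{\mathbf g}.
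\]
For $\mathbf Z$, the first line of (\ref{div}) equals $-\frac23\alpha^{-2}D^i(\alpha^2D_ik)$ and the second line vanishes. By the Bianchi identity, for $\widetilde{\mathbf G}=\mathbf G-\mathbf Z$ the two lines equal
\begin{equation}\label{bianchi}
\tfrac23\alpha^{-2}D^i(\alpha^2D_ik)\qquad\text{and}\qquad0.
\end{equation}
By the Gauss, Codazzi and Raychaudhuri equations, the components of $\widetilde{\mathbf G}$ satisfy
\begin{equation}\label{Gt}
e=\tfrac12(\bar R-|A|^2),\qquad \mathsf m_i=D^jA_{ij},\qquad e+\operatorname{tr}s=2\big(\alpha^{-1}D^iD_i\alpha-|A|^2\big).
\end{equation}
The trace-free part of $s$ is that of
$-\alpha^{-1}(\mathcal L_{\alpha n}K_{ij}+D_iD_j\alpha)+\bar R_{ij}+kK_{ij}-2K_{il}K^l{}_j$.
Thus $\widetilde{\mathbf G}$ contains no second time derivative. It is linear in $\nabla_x^2U$ and $\partial_t\nabla_xU$, and quadratic in the first derivatives.

Our $U$ has bounded $\nabla_x^2U$, and locally $\partial_t\nabla_xU\in L^2$ and $\partial_tU\in L^6$. By mollification, $\widetilde{\mathbf G}\in L^2_{loc}$ and (\ref{bianchi}) holds in distributions. Testing the Vlasov equation with $p_i$ and $\mathsf e$ shows that $\mathbf T$ is divergence free. We have $\bar R=-8\psi^{-5}\Delta\psi$, $D^iD_i\alpha=\psi^{-6}(\psi\Delta\chi-\chi\Delta\psi)$ and $D^jA_{ij}=\psi^{-6}\partial_j(\psi^2A_{ij})$. So (\ref{field}) and (\ref{Gt}) say that $\hat s=\widetilde{\mathbf G}-8\pi\mathbf T$ is spatial and trace-free.

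The tangential identity now reads $\partial_j(\alpha\psi^2\hat s_{ij})=0$. By spherical symmetry, $\alpha\psi^2\hat s=c(t)|x|^{-3}(\hat x\otimes\hat x-\frac13\delta)$, where $\hat x=x/|x|$. This is locally square integrable only if $c=0$. The normal identity then becomes $\dv(\chi^2\nabla k)=0$. Since $k(t)\in\Hp$ for almost every $t$, we get $k=0$. Hence $\mathbf Z=0$ and $\mathbf G=8\pi\mathbf T$.
\end{proof}

\subsection{The field equations near the static solution}

Equations (\ref{field}) are the Euler-Lagrange equations, at fixed $f$, of the functional (compare~\cite{Ise})
\[
\int\cH(U,p)f\rd z-\frac1{2\pi}\int\nabla\psi\cdot\nabla\chi\rd x-\frac1{64\pi}\int\frac{\psi^7}\chi|\sS\beta|^2\rd x .
\]
For $u=U-U_0$ define
\[
\Theta u=\partial_U\cH(U_0,p)\cdot u,\qquad \Theta_u^*h=\int\partial_U\cH(U_0+u,p)\,h\rd p,\qquad\Theta^*=\Theta_0^* .
\]
The maps $\Theta:\Hp\to H^1(\Omega)$ and $\Theta^*:L^q(\Omega)\to L^q(B)$ are bounded. The equations take the form
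\begin{equation}\label{PQ}
Pu+Q(u)+\Theta_u^*(f-f_0)=0,
\end{equation}
where $P$ is the Hessian of the functional at $(U_0,f_0)$:
\[
Pu=\Big(\frac{\Delta u_\chi}{2\pi}-Vu_\chi+V_1u_\psi,\ \ \frac{\Delta u_\psi}{2\pi}-Vu_\psi,\ \ \frac{\dv(\lambda\,\sS\beta)}{16\pi}\Big).
\]
Here $\lambda=\psi_0^7/\chi_0$, $V_1=\int\partial_\psi^2\cH\, f_0\rd p$ and $V=-\int\partial_\psi\partial_\chi\cH\, f_0\rd p\ge0$. The term $Q(u)$ consists of the second order Taylor remainder of $\Theta_u^*f_0$, the two terms containing $|\sS\beta|^2$, and $\frac1{16\pi}\dv((\psi^7/\chi-\lambda)\sS\beta)$. For $u,u'$ small in $X$, the inequalities of H\"older and Sobolev give
\begin{equation}\label{Q}
\|Q(u)\|_Y\le C\|u\|_X^2,\qquad
\|Q(u)-Q(u')\|_\Hm\le C(\|u\|_X+\|u'\|_X)\|u-u'\|_\Hp .
\end{equation}

\begin{lemma}\label{lem_G}
The operator $\cG=-P^{-1}:\Hm\to\Hp$ exists and is bounded and symmetric. It is bounded from $Y$ to $X$. For $S$ supported in $B$ and $2\le q\le\infty$, one has $\|\cG S\|_{W^{2,q}(B)}\le C\|S\|_{L^q}$.
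\end{lemma}
\begin{proof}
The system is triangular. We solve for $u_\psi$, then $u_\chi$, then $\beta$, by the Lax-Milgram lemma, using $V\ge0$ and $\int|\sS\beta|^2\ge2\int|\nabla\beta|^2$. The symmetry of $\cG$ follows from that of $P$. If $S\in L^2$, then $u_\psi,u_\chi\in H^2(B)\subset L^\infty(B)$, so the terms with $V,V_1$ may be treated as bounded sources. Let $\varrho=|x|$. For a radial function $v$ and for $\beta=b(\varrho)x$ one has
\begin{equation}\label{radial}
v'(\varrho)=\frac1{\varrho^2}\int_0^\varrho y^2\Delta v\rd y,\qquad
b'(\varrho)=\frac3{4\lambda\varrho^4}\int_0^\varrho y^3\,\hat x\cdot\dv(\lambda\,\sS\beta)\rd y .
\end{equation}
The second derivatives are controlled by $v'',v'/\varrho$ and by $b',\varrho b''$. The bounds follow from (\ref{radial}) and Hardy's inequality.
\end{proof}

\subsection{The linear response of the cluster}

We use the following part of \cite[Theorem 2.2]{LZ}. The hypotheses there hold because $\mathcal L$ has finite Morse index, finite-dimensional kernel, and no other spectrum near zero.

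\begin{theorem}[Lin and Zeng]\label{thm_LZ}
On a real Hilbert space, let $\mathcal J$ be anti-self-adjoint, and let $\mathcal L-I$ be compact and symmetric. Then $\mathcal{JL}$ generates a $C^0$ group. There are complementary bounded projections $\Pi_s,\Pi_{cu}$ commuting with the group, a number $c>0$ and an integer $n_0\ge0$ such that, for $t\ge0$,
\[
\|e^{t\mathcal{JL}}\Pi_s\|\le Ce^{-ct},\qquad\|e^{-t\mathcal{JL}}\Pi_{cu}\|\le C\langle t\rangle^{n_0}.
\]
\end{theorem}

Let $\eta=|\varphi'(H_0)|^{1/2}$, with $\varphi'(E_0):=0$. This function is bounded and invariant under $\Phi_t$, and $\{f_0,a\}=\eta^2\cD a$. We apply Theorem~\ref{thm_LZ} on $L^2(\Omega)$ with
\[
\mathcal J=-\cD,\qquad\mathcal L=I+\eta\Theta\cG\Theta^*\eta .
\]
The operator $\mathcal J$ generates a unitary group. By Lemma~\ref{lem_G}, $\mathcal L-I$ is compact and symmetric, and $\mathcal{JL}-\mathcal J$ is bounded. We define
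\begin{equation}\label{gamma0}
\gamma_0=1-\frac1{4(n_0+4)},\qquad\sigma_0=\frac1{\gamma_0}.
\end{equation}

From now on $\gamma_0<\gamma<1/\sigma$, $\delta=1-\gamma$ and $w(t)=e^{-t^\gamma}$. For $s\ge t$ one has $s^\gamma-t^\gamma\ge c\min\{(s-t)t^{-\delta},(s-t)^\gamma\}$, and $\gamma>1/2$. Hence for $t\ge1$, $n\ge0$, $c>0$ and real $N$,
\begin{gather}
\int_t^\infty\langle s-t\rangle^ns^Nw(s)\rd s\le Ct^{N+(n+1)\delta}w(t),\label{w1}\\
\int_1^te^{-c(t-s)}s^Nw(s)\rd s\le Ct^Nw(t),\qquad
\int_{t+ct^\gamma}^\infty s^Nw(s)\rd s\le Ct^{-1}w(t).\label{w2}
\end{gather}
The response of $f_0$ to a metric perturbation $u$ is
\begin{equation}
h_0[u](t)=\int_t^\infty\big(\eta^2\cD\Theta u(s)\big)\circ\Phi_{s-t}\rd s .
\end{equation}

\begin{lemma}\label{lem_lin}
Let $T\ge1$, and let $v\in C([T,\infty);\Hp)$ satisfy $\|v(t)\|_\Hp\le t^Nw(t)$. Put $S=\eta\cD\Theta v$ and
\begin{equation}\label{xi}
\xi(t)=\int_t^\infty e^{(t-s)\mathcal{JL}}\Pi_{cu}S(s)\rd s-\int_T^te^{(t-s)\mathcal{JL}}\Pi_sS(s)\rd s,\qquad
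\tilde u=v+\cG\Theta^*\eta\xi .
\end{equation}
Then $\|\xi(t)\|_{L^2}\le Ct^{N+(n_0+1)\delta}w(t)$ with $C$ independent of $T$, and
\begin{equation}\label{volterra}
\tilde u=v+\cG\Theta^*h_0[\tilde u].
\end{equation}
\end{lemma}
\begin{proof}
The bound follows from $\|S\|_{L^2}\le C\|v\|_\Hp$, (\ref{w1}) and (\ref{w2}). The function $\xi$ is a mild solution of $\partial_t\xi=\mathcal{JL}\xi-S$. Since $\mathcal{JL}-\mathcal J$ is bounded, it is also a mild solution of $\partial_t\xi+\cD\xi=-\eta\cD\Theta\tilde u$. As $\xi(t)\to0$, Duhamel's formula from $t=\infty$ gives $\eta\xi=h_0[\tilde u]$.
\end{proof}

\section{Phase mixing on the static background}

\subsection{Admissible orbits: proof of Proposition \ref{prop_adm}}

The condition $\nabla_p\omega\ne0$ does not depend on the spatial coordinates, so we may use the area radius $r$. Write $\alpha_0=e^\mu$, and let $\wp=\Sigma/3\le\rho/3$ be the static pressure. Then
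\begin{equation}\label{TOV}
m'=4\pi r^2\rho,\qquad\mu'=\frac{m+4\pi r^3\wp}{r(r-2m)},\qquad\wp'=-(\rho+\wp)\mu' .
\end{equation}
An orbit of energy $E$ satisfies
\[
E^2=\mathcal V_L(r)+e^{2\mu}(1-2m/r)p_r^2,\qquad\mathcal V_L=e^{2\mu}(1+L^2/r^2).
\]
The circular orbit of radius $r$ has $L^2=r^3\mu'/(1-r\mu')$. The square of the frequency of small radial oscillations about it is
\[
\kappa^2=e^{2\mu}(1-2m/r)\big(\mu''-2\mu'^2+3\mu'/r\big),
\]
and $\mathrm dL^2/\mathrm dr$ has the sign of $\kappa^2$. By (\ref{TOV}),
\begin{equation}\label{kappa}
e^{-2\mu}\kappa^2=\Big(\frac m{r^3}+4\pi\wp\Big)(1-4r\mu')+4\pi(\rho+\wp)(1+r\mu')+8\pi\wp .
\end{equation}
Expand $\rho=\rho_c+\rho_2r^2+O(r^4)$ and $\wp=\wp_c+\wp_2r^2+O(r^4)$. Then $\rho_2\le0$ and $\wp_2=-\frac{2\pi}3(\rho_c+\wp_c)(\rho_c+3\wp_c)<0$, and (\ref{kappa}) gives
\[
e^{-2\mu(0)}\kappa^2=\tfrac{16\pi}3(\rho_c+3\wp_c)+4\pi\big(\tfrac65\rho_2+2\wp_2\big)r^2+O(r^4).
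\]
So, at any redshift, $\kappa^2>0$ and $\mathrm d\kappa/\mathrm dL\ne0$ on the circular orbits of small radius.

Let $E_c(L)$ be the energy of these orbits. The radial period is
\[
\frac{2\pi}\omega=2\int\frac{Ee^{-\mu}\rd r}{\sqrt{(1-2m/r)(E^2-\mathcal V_L)}} .
\]
Substitute $\mathcal V_L=E_c^2+y^2$ and then $y=(E^2-E_c^2)^{1/2}\sin\vartheta$. Odd powers of $y$ integrate to zero, so $\omega(E,L)$ extends analytically across $E=E_c(L)$, where it equals $\kappa$. On a circular orbit $H_0-E_c(L)$ has a local minimum, so $\nabla_pH_0=E_c'\nabla_pL$. Hence $\nabla_p\omega=(\mathrm d\kappa/\mathrm dL)\nabla_pL\ne0$ there. By continuity the neighboring non-circular orbits are admissible, and $\cA\ne\emptyset$.

Now assume ({\bf W}). Since $\rho$ is non-increasing, $4\pi r^3\wp\le m$, and so $r\mu'\le2m/(r-2m)<1/4$. By (\ref{kappa}), $\kappa^2>0$ for all $r$. Each $\mathcal V_L$ with $L>0$ therefore has exactly one critical point, a non-degenerate minimum. Thus $\cO$ has full measure in $\Omega_0$, and its orbits are labeled, up to rotation, by the connected set $\{L>0,\ E_c(L)<E<E_0\}$.

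Away from the turning points, $\nabla_pH_0$ and $\nabla_pL$ are independent. If $\nabla_p\omega$ vanishes at such a point, then $\omega_E=\omega_L=0$, and $\nabla_p\omega$ vanishes at the turning points too. So an orbit fails to be admissible exactly when the product of the values of $|\nabla_p\omega|^2$ at its two turning points is zero. This product is analytic in $(E,L)$ and not identically zero, so its zero set is null.

Finally, $\mu'\ge m/r^2$, $m$ is non-decreasing and $\mu(\infty)=0$. Hence $m(r)/r\le-\mu(r)\le-\mu(0)$, which is less than $1/10$ if the central redshift is at most $1/10$. \qed

\subsection{Free evolution of the final state}

Fix a compact set $\cK\subset\cA$ which contains the support of $g$ and is invariant under the flow and under rotations.

\begin{lemma}\label{lem_free}
\begin{enumerate}
\item[(a)] For spherically symmetric $a$ and $j=1,2$, one has on $\cK$
\[
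|\nabla^j(a\circ\Phi_t)|\le C\langle t\rangle^j\sum_{i=1}^j|\nabla^ia|\circ\Phi_t .
\]
In particular $|\nabla^jg(t)|\le C\langle t\rangle^j$.
\item[(b)] $g(t)=\dv_p\mathsf a(t)+\mathsf a_0(t)$, where $\mathsf a,\mathsf a_0$ are smooth in $z$, supported in $\cK$, and bounded by $C\langle t\rangle^{-1}$.
\item[(c)] Let $\mathsf c(U,p)$ be analytic for $\psi,\chi>0$. Uniformly in $x$ and for $U$ in a compact set,
\[
\Big|\int\mathsf c(U,p)g(t,x,p)\rd p\Big|+\Big|\int\mathsf c(U,p)\partial_tg(t,x,p)\rd p\Big|\le Ce^{-c|t|^{1/\sigma}} .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For each integer $n$, $a(\Phi_tz)=a(\Phi_{t-2\pi n/\omega(z)}z)$. Near a given point, fix $n=O(\langle t\rangle)$ so that $t-2\pi n/\omega$ is bounded, and differentiate. The quantities $|\nabla^ia|$ are rotation invariant.

(b) The function $\tilde g(\vartheta,z)=g(\Phi_{\vartheta/\omega(z)}z)$ is of Gevrey class $\sigma$ and supported in $z\in\cK$. It is $2\pi$-periodic in $\vartheta$ with mean zero, and $g(t,z)=\tilde g(-t\omega(z),z)$. Let $\Gamma=\int_0^\vartheta\tilde g$, which is periodic. For $|t|\ge1$ take
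\[
\mathsf a=-\frac1t\,\frac{\nabla_p\omega}{|\nabla_p\omega|^2}\,\Gamma(-t\omega(z),z).
\]
Then $\dv_p\mathsf a=g(t)+O(1/t)$. For $|t|<1$ take $\mathsf a=0$.

(c) We may assume $|t|\ge1$. Expanding $\tilde g$ in $\vartheta$ gives
\begin{equation}\label{fourier}
g(t,z)=\sum_{n\ne0}g_n(z)e^{-int\omega(z)},
\end{equation}
where $n^2g_n$ is bounded in the Gevrey class. Cover $\cK$ by finitely many open sets on which $x$, $\omega$ and two components of $p$ are analytic coordinates, and take a Gevrey partition of unity. Integrating by parts $N$ times in $\omega$ bounds the $n$-th integral by $C^{N+1}(N!)^\sigma|nt|^{-N}$. Optimize in $N$ and sum over $n$. The same proof applies to $\partial_tg(t)=-(\cD g)\circ\Phi_{-t}$.
\end{proof}

\subsection{An averaging lemma}

The next estimate is a dual form of velocity averaging~\cite{GLPS} for the flow $\Phi_t$. We give a direct proof.

\begin{lemma}\label{lem_avg}
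There is $\ell>0$ with the following property. If $0<\varepsilon\le1$, and $\|\nabla v(s)\|_{L^2}\le1$ and $\|v(s)\|_{L^2}\le\varepsilon$ for $0\le s\le\ell$, then
\[
\Big\|\nabla\int_0^\ell(\Theta v(s))\circ\Phi_s\rd s\Big\|_{L^2(\cK)}\le C\varepsilon^{1/3}.
\]
\end{lemma}
\begin{proof}
Let $x_s(z)$ be the position component of $\Phi_sz$. Multiply the gradient by a cutoff in $C_c^\infty(\cO)$ which equals $1$ on $\cK$. The terms in which $v$ is not differentiated are $O(\varepsilon)$ in $L^2$, since $\Phi_s$ preserves volume. The others have the form
\[
I(z)=\int_0^\ell b(s,z)(\partial_jv)(s,x_s(z))\rd s,
\]
where $v$ now denotes one component and $b$ is smooth and compactly supported in $z\in\cO$. Expand the square and change variables by $\Phi_s$. With $\tau=s'-s$, this gives $\|I\|_{L^2}^2=\int_0^\ell\int_0^\ell M(s,s')\rd s\rd s'$, where
\[
M(s,s')=\int\tilde b(s,s',z)\,\partial_jv(s,x)\,(\partial_jv)(s',x_\tau(z))\rd z
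\]
and $\tilde b$ is smooth, with $z$-support in a fixed compact subset of $\cO$. The Cauchy-Schwarz inequality gives $|M|\le C$.

On that compact set $\nabla_px_\tau=\tau\mathsf M(\tau,z)$, where $\mathsf M$ is smooth and $\mathsf M(0,z)=\nabla_p^2H_0>0$. Choose $\ell$ so that $\mathsf M$ is invertible for $|\tau|\le\ell$. Then $(\partial_jv)(s',x_\tau)$ is $\tau^{-1}$ times a combination, with smooth coefficients, of the derivatives $\partial_{p_i}[v(s',x_\tau)]$. The factor $\partial_jv(s,x)$ does not depend on $p$, so integration by parts in $p$ gives $|M|\le C\varepsilon/|\tau|$. Therefore $|M|\le C(\varepsilon/|\tau|)^{2/3}$, and $\|I\|^2_{L^2}\le C\varepsilon^{2/3}$.
\end{proof}

\section{Proof of Theorem \ref{thm}: the fixed point}

It suffices to treat $\gamma_0<\gamma<1/\sigma$ and to prove (\ref{main}) with $Ct^{10}w(t)$ on the right, since $\gamma$ can be increased slightly. We take $T\ge1$ large. The constants in this section are independent of $T$, and $o(1)$ denotes a quantity tending to zero as $T\to\infty$.

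\subsection{Definition of the map}

Let $\cS$ be the set of $u\in C([T,\infty);\Hp)$ such that, for all $t,t'\ge T$,
\begin{equation}\label{S}
\|u(t)\|_\Hp\le w(t),\qquad\|u(t)\|_X\le t^{10}w(t),\qquad\|u(t)-u(t')\|_\Hp\le|t-t'| .
\end{equation}
This set is convex. By the Arzel\`a-Ascoli theorem it is compact for locally uniform convergence in $t$. By (\ref{interp}), each $u\in\cS$ satisfies
\begin{equation}\label{C1}
\|u(t)\|_{C^1}\le Ct^6w(t).
\end{equation}

For $u\in\cS$ put $U=U_0+u$ and $W=H_U-H_0$. Then
\[
\|W\|_{C^1(\Omega)}\le C\|u\|_{C^1},\qquad\|W-\Theta u\|_{C^1(\Omega)}\le C\|u\|_{C^1}^2 .
\]
The Hamiltonian vector field of $H_U$ is continuous, locally Lipschitz in $z$ and of linear growth. It has a volume-preserving flow $\Phi^u_{s,t}$, from time $t$ to time $s$. Along a trajectory in $\Omega$, $|\mathrm dH_0/\mathrm ds|\le Cs^6w(s)$. We choose $T$ so that the integral of this bound over $[T,\infty)$ is less than $(E_1-E_0)/4$. Then a trajectory which meets $\Omega_0$ stays in the interior of $\Omega$.

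Along a trajectory, $F$ has derivative $\{F,W\}$ at almost every time. This bracket is supported in $\Omega_0$, and it is $O(s^7w(s))$ by Lemma~\ref{lem_free}(a). Hence
\begin{equation}\label{deff}
f[u](t,z)=\lim_{s\to\infty}F(s,\Phi^u_{s,t}z)
\end{equation}
exists, uniformly in $t,z$ and $u$. It is continuous, non-negative, supported in $\Omega$, and constant along trajectories. The difference $h=f[u]-F$ is
\[
h(t)=\int_t^\infty\{F,W\}(s)\circ\Phi^u_{s,t}\rd s .
\]
Split $h=h_0[u]+h_1+h_2$, where $h_2$ is the remainder and $h_1$ is the echo term
\[
h_1(t)=\int_t^\infty\{g(s),\Theta u(s)\}\circ\Phi_{s-t}\rd s .
\]
By (\ref{C1}) and (\ref{w1}),
\begin{equation}\label{hinf}
\|h(t)\|_{L^\infty}+\|h_0[u](t)\|_{L^\infty}\le Ct^8w(t).
\end{equation}
Define
\begin{equation}\label{defv}
\begin{split}
v&=\cG\big[\Theta_u^*(g(t)+h)+Q(u)-\Theta^*h_0[u]\big]\\
&=\cG\big[\Theta^*h_1+\Theta^*h_2+\Theta_u^*g(t)+(\Theta_u^*-\Theta^*)h+Q(u)\big],
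\end{split}
\end{equation}
which is continuous in $t$ with values in $\Hp$. Let $\mathcal Tu=\tilde u$ be given by (\ref{xi}). By (\ref{volterra}),
\begin{equation}\label{Tu}
\tilde u=\cG\big[\Theta_u^*(g(t)+h)+Q(u)+\Theta^*h_0[\tilde u-u]\big].
\end{equation}
So a fixed point of $\mathcal T$ solves (\ref{PQ}) with $f=f[u]$.

\subsection{Estimate for the echo term}

\begin{lemma}\label{lem_echo}
For $u\in\cS$, $\|\Theta^*h_1(t)\|_\Hm\le Ct^{3\delta-1/4}w(t)$.
\end{lemma}
\begin{proof}
The flow $\Phi_t$ preserves Poisson brackets, and $g(s)\circ\Phi_{s-t}=g(t)$. Hence
\[
h_1(t)=\{g(t),\Psi\},\qquad\Psi=\int_t^\infty(\Theta u(s))\circ\Phi_{s-t}\rd s .
\]
For a test field $\zeta$ with $\|\zeta\|_\Hp\le1$, we obtain
\begin{equation}\label{echo}
\langle\Theta^*h_1(t),\zeta\rangle=\int_\cK g(t)\{\Psi,\Theta\zeta\}\rd z .
\end{equation}
Let $u^\flat$ be a radial mollification of $u$ in $x$ at scale $\varepsilon$, and let $u^\sharp=u-u^\flat$. Then
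\[
\varepsilon^{-1}\|u^\sharp(s)\|_{L^2}+\|\nabla u^\sharp(s)\|_{L^2}+\|\nabla u^\flat(s)\|_{L^2}+\varepsilon\|\nabla^2u^\flat(s)\|_{L^2}\le Cw(s).
\]
Split $\Psi=\Psi^\sharp+\Psi^\flat$ accordingly. We have
\[
\Psi^\sharp=\sum_{j\ge0}I_j\circ\Phi_{j\ell},\qquad I_j=\int_0^\ell\big(\Theta u^\sharp(t+j\ell+s)\big)\circ\Phi_s\rd s .
\]
Each $I_j$ is spherically symmetric. Lemmas~\ref{lem_free}(a) and~\ref{lem_avg} give
\[
\|\nabla\Psi^\sharp\|_{L^2(\cK)}\le C\varepsilon^{1/3}\sum_{j\ge0}\langle j\rangle w(t+j\ell)\le C\varepsilon^{1/3}t^{2\delta}w(t).
\]
Since $g(t)$ is bounded, this also bounds the contribution of $\Psi^\sharp$ to (\ref{echo}).

For the other part, Lemma~\ref{lem_free}(a) and (\ref{w1}) give
\[
\|\nabla\Psi^\flat\|_{L^2(\cK)}+\|\nabla^2\Psi^\flat\|_{L^2(\cK)}\le C\varepsilon^{-1}t^{3\delta}w(t).
\]
Insert Lemma~\ref{lem_free}(b) in (\ref{echo}) and integrate by parts in $p$. No further derivative falls on $\zeta$, which depends only on $x$. So the contribution of $\Psi^\flat$ is at most $Ct^{-1}\varepsilon^{-1}t^{3\delta}w(t)$. Take $\varepsilon=t^{-3/4}$.
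\end{proof}

\subsection{Estimate for the remainder}

\begin{lemma}\label{lem_rem}
For $u\in\cS$, $\|\Theta^*h_2(t)\|_\Hm\le Ct^{-1}w(t)$.
\end{lemma}
\begin{proof}
Let $\zeta$ be smooth with $\|\zeta\|_\Hp\le1$, and put $b=\Theta\zeta$, so that $\|b\|_{H^1(\Omega)}\le C$. Both flows preserve volume, so
\begin{equation}\label{h2}
\begin{split}
\int h_2(t)\,b\rd z={}&\int_t^\infty\!\!\int_{\Omega_0}\{F,W-\Theta u\}(s)\;b\circ\Phi^u_{t,s}\rd z\rd s\\
&+\int_t^\infty\!\!\int_{\Omega_0}\{F,\Theta u\}(s)\,\big(b\circ\Phi^u_{t,s}-b\circ\Phi_{t-s}\big)\rd z\rd s .
\end{split}
\end{equation}
The first term is at most $C\int_t^\infty s^{13}w(s)^2\rd s\le Ct^{-1}w(t)$.

Choose $\Lambda>0$ with $|\nabla\Phi_\tau|\le e^{\Lambda|\tau|}$ on $\Omega$. For $t\le s'\le s$, the maps $\Xi_{s'}=\Phi_{t-s'}\circ\Phi^u_{s',s}$ preserve volume and send $\Omega_0$ into $\Omega$. They join $\Phi^u_{t,s}$ to $\Phi_{t-s}$, and $|\partial_{s'}\Xi_{s'}|\le Ce^{\Lambda(s'-t)}\|u(s')\|_{C^1}$. Therefore
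\[
\|b\circ\Phi^u_{t,s}-b\circ\Phi_{t-s}\|_{L^2(\Omega_0)}\le C\min\big\{1,\ e^{\Lambda(s-t)}t^7w(t)\big\}.
\]
Recall that $|\{F,\Theta u\}(s)|\le Cs^7w(s)$. For $s-t\le t^\gamma/(2\Lambda)$ we have $e^{\Lambda(s-t)}\le w(t)^{-1/2}$, so this range contributes at most $Ct^{15}w(t)^{3/2}$ to the second term of (\ref{h2}). In the remaining range we use the bound by a constant and (\ref{w2}).
\end{proof}

\subsection{$\mathcal T$ maps $\cS$ into itself}

\emph{The low norm.} The last three terms in the second line of (\ref{defv}) are $O(t^{20}w(t)^2)$ in $Y$. This follows from Lemma~\ref{lem_free}(c) with $\gamma<1/\sigma$, from (\ref{hinf}), and from (\ref{Q}). With Lemmas~\ref{lem_echo} and~\ref{lem_rem} we obtain
\begin{equation}\label{vlow}
\|v(t)\|_\Hp\le Ct^{3\delta-1/4}w(t).
\end{equation}
So Lemma~\ref{lem_lin} applies, and
\[
\|\xi(t)\|_{L^2}+\|\tilde u(t)\|_\Hp\le Ct^{(n_0+4)\delta-1/4}w(t).
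\]
The exponent is negative by (\ref{gamma0}). For large $T$ this gives the first condition in (\ref{S}).

\emph{The high norm.} The first line of (\ref{defv}) and (\ref{hinf}) give $\|v(t)\|_X\le Ct^8w(t)$. By (\ref{interp}) and (\ref{vlow}), $\|v(t)\|_{C^1}\le Ct^5w(t)$. Since $\|\tilde u-v\|_{H^2(B)}\le C\|\xi\|_{L^2}$, it follows that $\|\tilde u(t)\|_{W^{1,6}(B)}\le Ct^5w(t)$. Now use
\[
\|h_0[\tilde u](t)\|_{L^q}\le C\int_t^\infty\|\tilde u(s)\|_{W^{1,q}(B)}\rd s
\]
twice in (\ref{volterra}), together with Lemma~\ref{lem_G}. With $q=6$ and $W^{2,6}(B)\subset C^1(\overline B)$, we get $\|\tilde u(t)\|_{C^1(\overline B)}\le Ct^6w(t)$. With $q=\infty$, we get
\begin{equation}\label{high}
\|h_0[\tilde u](t)\|_{L^\infty}\le Ct^7w(t),\qquad\|\tilde u(t)\|_X\le Ct^8w(t).
\end{equation}
For large $T$ this gives the second condition in (\ref{S}).

\emph{Lipschitz continuity in time.} We compare the bracket in (\ref{Tu}) at times $t$ and $t'$ in the norm of $\Hm$, changing one factor at a time.

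Replacing $u(t)$ by $u(t')$ in $\Theta_u^*$ and $Q$ costs $o(1)\|u(t)-u(t')\|_\Hp$. This follows from Lemma~\ref{lem_free}(c) with $\mathsf c=\partial_U^2\cH$, from (\ref{hinf}), and from (\ref{Q}). Replacing $g(t)$ by $g(t')$ costs $o(1)|t-t'|$, again by Lemma~\ref{lem_free}(c). Finally, in distributions,
\[
\partial_th=-\{h,H_U\}-\{F,W\},\qquad(\partial_t+\cD)h_0[\tilde u-u]=-\eta^2\cD\Theta(\tilde u-u).
\]
We test these equations with $\partial_U\cH(U(t'),p)\cdot\zeta$ and $\Theta\zeta$, whose norms in $H^1(\Omega)$ are at most $C\|\zeta\|_\Hp$, and move the transport derivatives onto the test functions. By (\ref{C1}), (\ref{hinf}) and (\ref{high}), the changes of $h$ and $h_0$ cost $o(1)|t-t'|$.

Altogether $\|\tilde u(t)-\tilde u(t')\|_\Hp\le o(1)|t-t'|$, which gives the third condition in (\ref{S}).

\subsection{End of the proof}

Let $u_n\to u$ in $\cS$. By (\ref{interp}) and (\ref{C1}), $u_n\to u$ in $C^1$ uniformly in $t$, and the flows converge locally uniformly. Since the limit (\ref{deff}) is uniform in $u$, we have $f[u_n](t)\to f[u](t)$ uniformly in $z$. Likewise $h_0[u_n](t)\to h_0[u](t)$. With (\ref{Q}) this gives $v_n(t)\to v(t)$ in $\Hp$ for each $t$. By (\ref{vlow}) and dominated convergence in (\ref{xi}), $\mathcal Tu_n(t)\to\mathcal Tu(t)$ for each $t$. The convergence is locally uniform by equicontinuity, so $\mathcal T$ is continuous.

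The Schauder-Tychonoff theorem provides a fixed point $u\in\cS$. The pair $U=U_0+u$, $f=f[u]$ satisfies (\ref{field}). Since $f$ is continuous, formula (\ref{radial}) with $\lambda$ replaced by $\psi^7/\chi$ shows that $\nabla_x^2U$ is continuous. By Lemma~\ref{lem_red}, $(U,f)$ is a solution. The estimate (\ref{main}) follows from (\ref{S}) and (\ref{hinf}).

The choice of $T$ used $g$ only through $\cK$, $\|g\|_{L^\infty}$, and the bounds of Lemma~\ref{lem_free} for $t\ge T$. If $\varepsilon>0$ is small, the freely evolving function $\varepsilon g(t-T)$ obeys the same bounds for $t\ge T$. Applying the construction to it and shifting time by $T$ proves the last assertion. \qed

\section{Proof of Corollary \ref{cor} and Proposition \ref{prop_reg}}

\subsection{Completeness, convergence and the rate}

(i) A causal geodesic is a trajectory of the Hamiltonian $\alpha\mathsf e-\beta\cdot p$, where now $\mathsf e=(m_0^2+\psi^{-4}|p|^2)^{1/2}$ and $m_0\in\{0,1\}$. Let $\mathsf H_0$ be the corresponding static Hamiltonian. Along the trajectory, $|\mathrm d\mathsf H_0/\mathrm dt|\le C\|u(t)\|_{C^1}\mathsf H_0$. So $\mathsf H_0$ and $\mathsf e$ stay between positive constants, and the trajectory exists for all later $t$. The derivative of the affine parameter with respect to $t$ is $\alpha/\mathsf e$, which is bounded below.

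(ii) The convergence of $\rho,J,\Sigma$ follows from (\ref{main}) and Lemma~\ref{lem_free}(c). The other statements follow from (\ref{main}), Lemma~\ref{lem_free}(b) and $\|g(t)\|_{L^q}=\|g\|_{L^q}$.

(iii) Suppose that $\|u(t)\|_{L^\infty}$ decays exponentially. By interpolation so does $\|u(t)\|_{C^1}$, and hence so does $\|h(t)\|_{L^\infty}$. For $\zeta\in C_c^\infty$ put $M(t)=\langle\Theta^*g(t),\zeta\rangle$, $t\in\mathbb R$. This function is integrable by Lemma~\ref{lem_free}(c). By (\ref{PQ}),
\[
\Theta^*g(t)=-Pu-Q(u)-\Theta_u^*h-(\Theta_u^*-\Theta^*)g(t),\qquad t\ge T,
\]
so $M$ decays exponentially as $t\to+\infty$. Therefore $\widehat M(\tau)=\int M(t)e^{-i\tau t}\rd t$ is holomorphic in a strip $0<\operatorname{Im}\tau<c'$ and continuous up to the real axis. By (\ref{fourier}) it vanishes on the real interval $|\tau|<\min_\cK\omega$. By Schwarz reflection $\widehat M\equiv0$, and so $M(0)=0$. Thus $\Theta^*g=0$. The $\beta$-component of this identity is $\int pg\rd p=0$, a contradiction. \qed

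\subsection{Regularity under ({\bf W})}

\emph{Step 1: $|\nabla\Phi_t|\le C\langle t\rangle^3$ on $\Omega$.} Let $y=(|x|^2,x\cdot p,|p|^2)$, and write $H_0=\mathsf H(y_1,y_3)$, with $\mathsf H\in C^3$. Then
\[
\dot y_1=4\mathsf H_{y_3}y_2,\qquad\dot y_3=-4\mathsf H_{y_1}y_2,\qquad\dot y_2=2(y_3\mathsf H_{y_3}-y_1\mathsf H_{y_1}).
\]
It follows that $\ddot y_2+q(y)y_2=0$ for some $C^1$ function $q$. The fixed points of this system are the circular orbits and the origin. By Section 4.1 they are stable, and $q=\kappa^2>0$ there. Every other orbit in $\Omega$ is periodic in $y$, and $y_2$ has two simple zeros in each period. By the implicit function theorem, the period $\mathsf P(y)$ is $C^1$ away from the fixed points.

We claim that $\nabla\mathsf P$ is bounded. Near the fixed points write $(\dot y_2,y_2)=\varrho(\cos\theta,\sin\theta)$. Then
\[
\dot\theta=\cos^2\theta+q(y)\sin^2\theta,
\]
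which lies between two positive constants. Treat $\theta$ as an independent variable, and let $\tilde{\mathsf P}(y,\theta)$ be the time in which it increases by $2\pi$. This is a $C^1$ function, and $\mathsf P(y)=\tilde{\mathsf P}(y,\theta(y))$. Since $\mathsf P$ is constant along orbits, at $\theta=\theta(y)$ we have
\[
\partial_\theta\tilde{\mathsf P}=-\nabla_y\tilde{\mathsf P}\cdot\dot y/\dot\theta=O(\varrho).
\]
As $|\nabla_y\theta|\le C/\varrho$, the claim follows. Also $\mathsf P$ lies between two positive constants.

The equations $\dot x=2\mathsf H_{y_3}p$, $\dot p=-2\mathsf H_{y_1}x$ show that $\Phi_tz=\mathsf R(t,y)z$, where $\mathsf R\in SL_2(\mathbb R)$ acts on the pair $(x,p)$. With $N=\mathsf R(\mathsf P(y),y)$, periodicity gives
\[
\mathsf R(t,y)=\mathsf R(t-n\mathsf P,y)N^n .
\]
If $L\ne0$, then $x$ and $p$ are independent. The orbit is bounded, so the powers of $N$ are bounded and $|\operatorname{tr}N|\le2$. By the Cayley-Hamilton theorem, $|N^n|\le C\langle n\rangle$ with a uniform constant. Since $\nabla N$ is bounded, $|\nabla(N^n)|\le C\langle n\rangle^3$. Choosing $n$ so that $t-n\mathsf P$ is bounded proves Step 1 on a dense set, and hence everywhere.

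\emph{Step 2: the perturbed flow.} Let $H_0(z)<(E_0+E_1)/2$; this open set contains the support of $f(T)$. The trajectory $Z(s)=\Phi^u_{s,T}z$ stays in $\Omega$. By Step 1, the curve $\Phi_{-s}Z(s)$ lies in $\Omega$ and has speed $O(s^9w(s))$. It converges to a point $z_\infty$, and
\[
|Z(s)-\Phi_sz_\infty|\le Cs^{13}w(s).
\]
The coefficients of the variational equations along $Z(s)$ and $\Phi_sz_\infty$ therefore differ by $O(s^{13}w(s))$. So the matrix $\mathsf N(s)=(\nabla\Phi_s(z_\infty))^{-1}\nabla\Phi^u_{s,T}(z)$ satisfies $|\dot{\mathsf N}|\le Cs^{19}w(s)|\mathsf N|$, and it is bounded. Hence $|\nabla\Phi^u_{s,T}(z)|\le C_Ts^3$.

\emph{Step 3: conclusion.} By (\ref{deff}), $f(T)=\varphi(\mathsf E)+\mathsf F$, where
\[
\mathsf E=H_0+\int_T^\infty\{H_0,W\}(s,Z(s))\rd s,\qquad
\mathsf F=g(T)+\int_T^\infty\{g(s),W\}(s,Z(s))\rd s .
\]
By Step 2, (\ref{S}) and Lemma~\ref{lem_free}(a), we may differentiate under the integrals. So $\mathsf E$ and $\mathsf F$ are $C^1$. Thus $f(t)=f(T)\circ\Phi^u_{T,t}$ is locally Lipschitz, and it is $C^1$ if $\nu>1$.

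In the latter case consider the equation $u=\cG[\Theta_u^*(f(t)-f_0)+Q(u)]$ in $X\cap C^2$. Its right side is $C^1$ in $(t,u)$. For large $T$ its derivative in $u$ is small, by Lemma~\ref{lem_free}(c) and (\ref{hinf}). By the implicit function theorem, $u\in C^1([T,\infty);X\cap C^2)$. The identity $k=0$ reads $\partial_t\psi=\beta\cdot\nabla\psi+\frac16\psi\dv\beta$, so $\partial_t^2\psi$ is continuous. The derivatives $\partial_t^2\alpha$ and $\partial_t^2\beta$ do not occur in $\mathbf G$. \qed

\section{Conclusion}

We have shown that every isotropic cluster satisfying ({\bf A1}) is the limit of an infinite-dimensional family of non-static solutions of the Einstein-Vlasov system, and that the convergence is by phase mixing. The final state can be prescribed on the admissible orbits with no restriction on its amplitude other than positivity. The Hamiltonian structure of the linearized system takes the place of a stability assumption, so the result also covers the unstable, highly relativistic clusters.

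Several questions remain:
\begin{enumerate}
\item Is the solution with a given final state unique when the cluster has no growing mode? Our fixed-point argument gives existence only.
\item Can the Gevrey index be raised to the value $3$ known for homogeneous plasmas, and can final states which charge non-admissible orbits be attained?
\item Do all small smooth perturbations of a linearly damped cluster relax?
\end{enumerate}

\end{document}
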